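# The classification of transitive pseudo-Anosov flows up to almost equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify transitive pseudo-Anosov flows on closed orientable 3-manifolds up to orbit equivalence off finitely many closed orbits. The only invariants are the orientability of the foliations and the numbers of half-leaves at the singular orbits. It follows that any two such flows are almost commensurable, as Ghys conjectured for Anosov flows. We also determine the minimal genus of a Birkhoff section of every such flow. One case of the classification is the Christy–Fried–Ghys conjecture.

## 1. Introduction

Throughout, 3-manifolds are connected and oriented, and Anosov flows count as pseudo-Anosov. Two flows are *almost equivalent*, written $\phi\sim\psi$, if they are orbit equivalent after finitely many closed orbits are removed from each. They are *almost commensurable* if, after such a removal, they have orbit equivalent finite covers.

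For a closed orbit $\gamma$ of a pseudo-Anosov flow $\phi$, let $d(\gamma)$ be its number of stable half-leaves. This is the number of cycles in which the return map permutes the stable prongs. Regular orbits have $d\le2$. Let $D(\phi)$ be the finite multiset of those values $d(\gamma)$ that are at least $3$. Call $\phi$ *orientable* if its foliations are coorientable off the singular orbits.

**Theorem A.** *Two transitive pseudo-Anosov flows on closed oriented 3-manifolds are almost equivalent if and only if they have the same multiset $D$ and are both orientable or both non-orientable.*

*Every finite multiset of integers $\ge3$ occurs for a non-orientable flow. It occurs for an orientable flow if and only if its entries are even and $\sum_{d\in D}(d-2)\equiv0\pmod4$.*

**Theorem B.** *Any two transitive pseudo-Anosov flows on closed oriented 3-manifolds are almost commensurable.*

**Theorem C.** *The minimal genus of a Birkhoff section of such a flow is $1+\frac14\sum_{d\in D}(d-2)$ if the flow is orientable, and $0$ otherwise.*

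### Previous results

Ghys conjectured that all transitive Anosov flows in dimension three are almost commensurable (see the history in [T2, §1]). Dehornoy [D1] proved this for suspensions and geodesic flows.

The Christy–Fried–Ghys conjecture says that all orientable transitive Anosov flows are almost equivalent. It was known for the following families:

- suspensions, by Minakawa and Dehornoy–Shannon [DS];
- geodesic flows of surfaces and of many orbifolds [F, D2];
- flows with a Birkhoff section of Penner type, and flows on graph manifolds, by Tsang [T2, T3].

Further special cases are listed in [BST]. The best general result is due to Barthelmé, Salmoiraghi and Tsang [BST]. They reduce every orientable transitive Anosov flow to a suspension, but they use an additional operation, bicontact padding, which was not known to preserve almost equivalence. For flows with singular orbits, Tsang [T3] reduced flows on graph manifolds to totally periodic flows and suspensions.

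Theorem B proves Ghys' conjecture and extends it to pseudo-Anosov flows. The orientable case $D=\emptyset$ of Theorem A is the Christy–Fried–Ghys conjecture. I know of no earlier classification in the singular or non-orientable cases.

### Method

The key idea of [DS] is that inserting a Dehn twist of the correct sign into the monodromy does not change the almost equivalence class. There it is used to delete twists until the simplest monodromy remains.

We use this idea, in the general form proved by Tsang [T1], in the opposite direction. We take an arbitrary flow tangent to a contact structure, with no hyperbolicity, and insert so many twists that it becomes pseudo-Anosov. Further twists do not change the class of the result, so this class is independent of all choices (§4). It is invariant under deformations and under suitable contact surgeries. Since it is also defined for overtwisted contact structures, it can be computed using Eliashberg's h-principle and a bordism argument (§5).

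The link between Anosov flows and contact structures is due to Mitsumatsu and Eliashberg–Thurston. Its use for surgery follows Foulon–Hasselblatt, Salmoiraghi and [BST]. The proof relies on two theorems of the preprint [T1], stated below as (Q2) and (Q3). It gives no bound on the number of orbits removed.

## 2. Inserting twists

Let $C_d$ be the flat cone of angle $d\pi$, where $d\ge3$, with local flat coordinates $(u,v)$ defined up to a common sign. For $a>0$, the *tube* $T(d,a)$ is a neighbourhood of the core of $C_d\times\mathbb R/\mathbb Z$, equipped with
$$X_0=\partial_t+a(u\partial_u-v\partial_v),\qquad Q_0=du^2-dv^2.$$

In §§2–5, a *flow* consists of:

- a closed oriented 3-manifold $M$;
- a possibly empty link $\Sigma$ whose components have neighbourhoods identified with tubes;
- a smooth nonvanishing vector field $X$ on $M^\circ=M\setminus\Sigma$, equal to $X_0$ near $\Sigma$.

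We write $\phi^t$ for the time-$t$ map. A *form* is a field $Q$ of quadratic forms on $TM^\circ/\mathbb RX$, and $\dot Q$ is its Lie derivative along $X$. A smooth form is a *Lyapunov form* if it takes both signs on every fibre, equals $Q_0$ near $\Sigma$, and has $\dot Q$ positive definite.

Let $A\subset M^\circ$ be a compact embedded annulus transverse to $X$, and let $\sigma$ be a diffeomorphism of $A$ equal to the identity near $\partial A$. *Regluing by $\sigma$* means cutting along $A$ and letting the orbit that arrives at $z$ continue from $\sigma(z)$.

A *profile* of degree $n\in\mathbb Z_{\ge0}$ is a smooth nondecreasing function $\rho$ on $[s_0,s_1]$ that equals $0$ near $s_0$ and $n$ near $s_1$. In coordinates $(\theta,s)\in\mathbb R/\mathbb Z\times[s_0,s_1]$ on $A$, its *twist* is $\sigma(\theta,s)=(\theta+\rho(s),s)$.

We quote three results.

**(Q1)** *A flow with a Lyapunov form $Q$ is pseudo-Anosov, with $Q>0$ on $E^u$ and $Q<0$ on $E^s$.* This is the quadratic form criterion of [L, W]. Near $\Sigma$ the flow is the standard model, and the estimates are uniform in the flat metric.

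**(Q2)** [T1, Theorem 1.9] *In a smooth path of pseudo-Anosov flows that is constant near the singular orbits, all flows are orbit equivalent.* This applies to smooth families of regluings, after identifying the manifolds.

**(Q3)** [T1, Construction 1.1, Theorem 1.3 and §4] *Let a transitive flow have a Lyapunov form $Q$. Let $A$ be a transverse annulus with coordinates $(h,s)$ in which $Q|_A=m\,dh\,ds$ with $m>0$. For each $n\ge1$ there is a profile of degree $n$ whose twist gives a pseudo-Anosov flow almost equivalent to the original one.*

Statement (Q3) is a special case of Tsang's theorem on horizontal Goodman surgery. His hypothesis is that the two coordinate foliations of $A$ have slopes of opposite signs with respect to $(E^u,E^s)$ and are *steady*. Steadiness means that, when an orbit returns to $A$, each transported tangent line is closer to $E^u$ than the corresponding tangent line at the point of return. This holds here because the two lines bound the cone $\{Q>0\}$, which the flow maps strictly into itself. His sign condition is that the twist maps this cone into itself, which holds because $\rho'\ge0$.

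We also use Lyapunov forms on $M^\circ$ *cut along* transverse annuli. Such a form is smooth up to each side of each annulus, and has no discontinuity near the annulus's boundary. Its incoming and outgoing limits are denoted $Q_-$ and $Q_+$.

**Lemma 2.1.**

(a) *Let $Q$ be a Lyapunov form on $M^\circ$ cut along $A$, and suppose $\sigma^*Q_+\ge Q_-$. Then the reglued flow has a Lyapunov form equal to $Q$ outside any given neighbourhood of $A$.*

(b) *Let $Q$ be a Lyapunov form and $A_0\subset\operatorname{int}A$ a compact set. There is $\kappa>0$ such that the reglued flow has a Lyapunov form whenever $\sigma$ is supported in $A_0$ and $\sigma^*Q-Q\ge-\kappa|\cdot|^2$.*

*Proof.* (a) In the reglued manifold let $t$ be the flow time from $A$. Let $Q_+$ denote $Q$ on $t\ge0$. Extend $Q$ from $t\le0$ to a smooth form $Q_-$ for small $t>0$, equal to $Q_+$ near $\partial A$. Then $Q_+-Q_-\ge-Ct|\cdot|^2$ for some constant $C$.

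Choose a nondecreasing $\chi(t)$ that passes from $0$ to $1$ in a short interval $(0,\tau)$ and satisfies $t\chi'\le\delta$. This is possible for every $\delta>0$. The derivative of $(1-\chi)Q_-+\chi Q_+$ is
$$(1-\chi)\dot Q_-+\chi\dot Q_++\chi'(Q_+-Q_-),$$
which is positive for small $\delta$ and $\tau$. On $A$, every convex combination lies between $Q_-$ and $Q_+$, so it takes both signs. This persists for small $t$.

(b) Fix a form $G\ge0$ supported in a flow box ending on $A$, vanishing near $\partial A$ and equal to $|\cdot|^2$ on $A_0$. For small $\kappa$, apply (a) to $Q-\kappa G$. ∎

Call a profile *$C$-steep* if $\rho'\ge C\operatorname{dist}(\rho,\mathbb Z)$. To construct such profiles, take $\rho_0$ of degree one with $\rho_0'>0$ exactly on an open interval, and with $\rho_0'/\min(\rho_0,1-\rho_0)\to\infty$ at the ends of that interval. For large $n$, the profile $n\rho_0$ is $C$-steep and has derivative at least $C$ on any given compact subinterval. For a fixed $n$, it becomes $C$-steep when its support is compressed.

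Consider now finitely many disjoint transverse annuli and a Lyapunov form on the cut manifold such that, on each annulus,
$$Q_\pm=ds\,(d\theta+b_\pm\,ds).\tag{1}$$
Given a profile on each annulus, denoted collectively by $\rho$, let $X_\rho$ be the reglued flow. By Lemma 2.1(a), it is pseudo-Anosov provided that
$$\rho'(s)+b_+(\theta+\rho(s),s)-b_-(\theta,s)\ge0.\tag{2}$$

**Lemma 2.2.** *Suppose that $\rho$ satisfies (2), and that $\tilde\rho$ is $C$-steep with $C>\max|\partial_\theta b_+|$. Then $\rho+\tilde\rho$ satisfies (2). If $X_\rho$ is transitive, then $X_{\rho+\tilde\rho}\sim X_\rho$.*

*Proof.* The first claim follows from
$$|b_+(\theta+\rho+\tilde\rho,s)-b_+(\theta+\rho,s)|\le C\operatorname{dist}(\tilde\rho,\mathbb Z)\le\tilde\rho'.$$

Almost equivalence preserves transitivity, so for the second claim we may treat one annulus $A$ at a time. Translate $s$ so that $s=0$ is an interior circle in a collar of $A$ where $\rho=0$ and $Q$ is smooth. Extend $\tilde\rho$ by constants, and put $\rho_\eta(s)=\tilde\rho(s/\eta)$ for $0<\eta\le1$. This profile is $C/\eta$-steep. By the first claim and (Q2), we may replace $\tilde\rho$ by $\rho_\eta$ with $\eta$ small.

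We are now twisting $X_\rho$ along a thin annulus around $s=0$. By Lemma 2.1(a), $X_\rho$ has a Lyapunov form equal to $Q$ near this circle.

Let $h$ be the circle coordinate that equals $\theta$ on $s=0$ and is constant along the second null direction of $Q|_A$. For $t\in[0,1]$ put $\theta_t=\theta+t(h-\theta)$. Then
$$Q|_A=m_t\,ds\,(d\theta_t+b_t\,ds),\qquad m_t=1+O(s),\qquad b_1=0.$$
If $\sigma$ is the twist of $\rho_\eta$ in the coordinates $(\theta_t,s)$, then
$$\sigma^*Q-Q=(m_t\circ\sigma-m_t)\,ds\,(d\theta_t+b_t\,ds)+(m_t\circ\sigma)(\rho_\eta'+b_t\circ\sigma-b_t)\,ds^2 .$$
The first term is $O(\eta)$, uniformly in $t$. The second is nonnegative for small $\eta$, by steepness. At $t=1$ it is nonnegative for every profile on the thin annulus.

So we can move $t$ from $0$ to $1$, and then interpolate linearly from $\rho_\eta$ to the profile that (Q3) provides on the thin annulus. By Lemma 2.1(b), all these flows are pseudo-Anosov. Now (Q2) and (Q3) finish the proof. ∎

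## 3. Legendrian flows

Write a Lyapunov form locally as a product $Q=\alpha\beta$ of 1-forms vanishing on $X$. For $\zeta\in\ker\alpha$ we have
$$\dot Q(\zeta)=d\alpha(X,\zeta)\,\beta(\zeta).\tag{3}$$
Hence the two null plane fields of $Q$ are contact structures, and they have opposite signs.

A *Legendrian flow* is a flow together with a positive contact structure $\xi$ on $M^\circ$ that contains $X$ and, near $\Sigma$, is the positive null plane field of $Q_0$. We do not assume that $\xi$ is coorientable. A flow with a Lyapunov form is thus a Legendrian flow.

A *deformation* is a smooth path of Legendrian flows that is constant near $\Sigma$. By Gray's theorem we may always keep $\xi$ fixed during a deformation.

A *window* is a rectangle transverse to $X$, with coordinates $(x,y)$ in which its Legendrian curves are the lines $y=\text{const}$. Extend $x,y$ to be constant along orbits, and let $p$ be the slope of $\xi$. This gives a *box* around the window, with coordinates $(x,y,p)$, in which
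$$\xi=\ker(dy-p\,dx),\qquad X\parallel\partial_p .$$

A *track* is an immersed Legendrian curve that is nowhere tangent to $X$. In a box, the tracks are the curves $(x,h(x),h'(x))$.

Let $\widehat M$ be a component of the orientation cover of the line bundle $\xi/X$. For $z,z'\in\widehat M$, write $z\to z'$ if a positively directed track goes from $z$ to $z'$. The Legendrian flow is *controllable* if this holds for all $z,z'$. The relation has three elementary properties.

1. It is transitive, since one can smooth $h$ at a junction.
2. It is open in $(z,z',X)$, where $X$ varies in the $C^0$ topology on sections of $\xi$. Indeed, $C^2$-small changes of $h$ move the endpoints freely.
3. It is unchanged when an endpoint moves along its orbit. For an endpoint at $x=0$, add $p_1\delta\,k(x/\delta)$ to $h$, where $k$ has compact support, $k(0)=0$, $k'(0)=1$, and $\delta$ is small. This shifts the endpoint by $p_1$ along the orbit, and the allowed size of $p_1$ depends only on the box.

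So $R=\{z:z\to z\}$ is open and invariant. If every orbit meets $R$, then the classes of mutual reachability form an open partition of $\widehat M$, and the flow is controllable.

**Lemma 3.1.**

(a) *A transitive flow with a Lyapunov form is controllable.*

(b) *Every Legendrian flow becomes controllable after a $C^0$-small deformation of $X$. Two controllable flows joined by a deformation are joined by a deformation through controllable flows.*

*Proof.* (a) The lifted flow on $\widehat M$ is transitive, because it extends to a pseudo-Anosov flow with dense closed orbits on a branched cover of $M$. The sets $\{z'':z\to z''\}$ and $\{z'':z''\to z'\}$ are nonempty, open and invariant. Therefore they meet.

(b) We create conjugate points, as in converse KAM theory.

*Step 1: conjugate points give closed tracks.* Suppose that $\xi/X$ turns by more than $\pi$, relative to the linearised flow, along an embedded orbit segment. Use the local orbit space and the angle of $\xi$ as coordinates. They identify a neighbourhood of a slightly shorter segment with $B\times J$, where $B$ is a disc and $J$ is an interval of length greater than $\pi$. Tracks correspond to curves in $B$ whose tangent angle stays in $J$. There are arbitrarily small figure-eight curves of this kind through the centre of $B$. So the orbit lies in $R$.

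*Step 2: one window.* Let $W_0$ be a compact rectangle in the interior of a window. In its box, replace the direction $\partial_p$ by the Legendrian direction
$$\partial_p+\delta\chi\sin(Ny)\,(\partial_x+p\,\partial_y).$$
Here $\delta>0$ is small, and $\chi$ is a cutoff supported in $|p|<\tau$ and equal to $1$ near a slightly larger rectangle $W_1$.

The orbits in the planes $y\in(2\pi/N)\mathbb Z$ are unchanged. Put $k=\delta N$. Where $\chi=1$, the linearised equation along these orbits is $x_1'=ky_1$, $y_1'=kp\,y_1$. It has the solution
$$y_1=e^{kp^2/2},\qquad x_1=k\int_0^pe^{kq^2/2}\,dq.$$
The function $\omega=y_1-p\,x_1$ satisfies $\omega(0)=1$, $\omega'(0)=0$ and $\omega''\le-k$. It therefore has two zeros in $|p|\le\sqrt{2/k}$. At these zeros the solution lies in $\xi$, so $\xi/X$ turns by at least $\pi$ between them.

By Step 1, for large $N$ the parts of these planes over $W_1$ lie in $R$. (We work in each lift of the box to $\widehat M$.) Each part is connected, so it lies in one class of mutual reachability. The straight tracks in the levels $p=\pm2\tau$ join consecutive planes, in one order at one level and in the other order at the other. Hence all points on these short tracks lie in $R$. For large $N$ they meet every orbit through $W_0$. Thus $W_0\subset R$.

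This construction is uniform over compact families of fields $X$ transverse to the window.

*Step 3: families.* Let $X_t$, $t\in[0,1]$, be a deformation. Every orbit in $M^\circ$ meets the compact complement of fixed small tubes. So we can cover $[0,1]$ by finitely many closed intervals and choose finitely many windows for each, such that the sets $\operatorname{int}W_0$ meet all orbits of $X_t$ for $t$ in that interval. This remains true for $C^0$-close fields that are unchanged near $\Sigma$.

Apply Step 2 to these windows in turn, with a cutoff in $t$. Make each perturbation so small that the inclusions $W_0\subset R$ already obtained persist. The resulting path is controllable throughout.

By the same compactness, controllability is $C^0$-open. So if the original endpoints were controllable, they are joined to the perturbed endpoints by controllable linear paths. ∎

## 4. An invariant of Legendrian flows

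**Theorem 4.1.** *One can assign to each Legendrian flow $\mathcal O$ an almost equivalence class $\Phi(\mathcal O)$ of transitive pseudo-Anosov flows, with the following properties.*

1. *$\Phi$ is invariant under deformation.*
2. *If $\mathcal O$ comes from a transitive flow with a Lyapunov form, then $\Phi(\mathcal O)$ is the class of that flow.*
3. *$\Phi$ is invariant under twisting, of any degree $n\in\mathbb Z$, along an embedded closed track.*

Twisting along an embedded closed track $c$ is defined as follows. Pushing $c$ along a Reeb field sweeps out a thin transverse annulus $B$ foliated by closed tracks. Reglue by a leaf-preserving Dehn twist $\sigma$ of degree $n$.

A neighbourhood of $B$ is naturally an open set in the space of contact elements of $B$, with $X$ tangent to the fibres. Gluing by $d\sigma$ and rescaling $X$ near $B$ therefore gives a Legendrian flow $\mathcal O(c,n)$, well defined up to deformation. The opposite twist along a parallel track undoes the operation.

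On $\xi$, this operation is contact $(-1/n)$-surgery. Indeed, the reglued neighbourhood is tight, because it embeds in the fibrewise universal cover of the space of contact elements of an annulus.

### 4.1. Nets

A form $Q$ is *compatible* if it vanishes on $\xi/X$, has $\dot Q>0$ on $\xi/X$, and equals $Q_0$ near $\Sigma$. By (3), compatible forms take both signs and make up a nonempty convex set. Fix one. Let $\alpha$ be a contact form, defined up to sign.

A *gauge* consists of a compact set $K\subset M^\circ$, a number $\varepsilon>0$, and a form $P=\lambda\alpha^2$ with $\lambda\ge0$ supported in $\operatorname{int}K$, such that:

- every half-orbit that does not converge to $\Sigma$ meets $K$;
- $\dot Q+P+\ell\dot P>0$ for all $\ell\in[0,\varepsilon]$.

Gauges exist. Since $\dot Q>0$ on $\ker\alpha$, we have $\dot Q+P>0$ once $\lambda$ is large on the compact set where $\dot Q$ is not positive definite. Then take $\varepsilon$ small.

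The *test segments* are the orbit segments $\phi^{(-\varepsilon,0)}(z)$ with $z\in K$. A set *blocks* if it meets every test segment. If an open transverse surface blocks, then by compactness of $K$ so does a relatively compact open part of it, and so does any small perturbation of that part.

A *net* is a finite family of disjoint transverse annuli, each foliated by closed tracks, whose interiors together block for some gauge. On each annulus we use action–angle coordinates $(\theta,s)$ for the area form determined by $Q$. The leaves are then the circles $s=\text{const}$, and $Q=ds\,(d\theta+b\,ds)$.

We say that a statement holds *for strong $\rho$* if there are a constant $C$, and a compact interval $J$ inside the open $s$-range of each annulus, such that it holds for all $C$-steep profiles with $\rho'\ge C$ on $J$.

**Lemma 4.2.** *For any net, $M^\circ$ cut along the net has a Lyapunov form satisfying (1) in these coordinates. Inequality (2) holds for strong $\rho$.*

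*Proof.* Choose a smooth function $q$ on the net, with values in $[0,1]$, that vanishes near the boundary and such that the interior of $\{q=1\}$ blocks. For $z\in K$, let $t_1<t_2<\cdots$ be the times at which the backward orbit of $z$ meets the net, and let $q_j$ be the values of $q$ at those points. Put
$$\ell(z)=\sum_j t_j\,q_j\prod_{i<j}(1-q_i).$$
The weights sum to $1$ and vanish when $t_j\ge\varepsilon$. So $0\le\ell\le\varepsilon$. The function $\ell$ is smooth on $\operatorname{int}K$ cut along the net, and $X\ell=1$.

The form $Q+\ell P$ takes both signs, and its derivative is $\dot Q+P+\ell\dot P>0$. It satisfies (1) because $P$ restricts to a multiple of $ds^2$.

Choose $J$ to contain the $s$-values of $\operatorname{supp}q$. Outside $J$ we have $b_+=b_-$, and (2) follows from steepness. On $J$ it follows from $\rho'\ge C$. ∎

Call a net $\mathcal A$ *transitive* if $X_\rho$ is transitive for strong $\rho$.

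**Lemma 4.3.** *For a transitive net, the class $[\mathcal A]$ of $X_\rho$ does not depend on the choice of strong $\rho$. Moreover:*

(a) *If two transitive nets consist of subannuli of one family of disjoint transverse annuli foliated by closed tracks, then their classes agree.*

(b) *The class is locally constant in smooth families $(X_t,Q_t,\mathcal A_t)$ of transitive nets with a common gauge.*

*Proof.* Let $\rho_1,\rho_2$ be strong profiles for the two nets in (a), which may be the same net. Regard them as profiles on the large family. We may take each of them steep enough to serve as $\tilde\rho$ in Lemma 2.2 for the Lyapunov form of the other net. Then
$$X_{\rho_1}\sim X_{\rho_1+\rho_2}\sim X_{\rho_2}.$$
This proves the first statement and (a).

In (b), the forms of Lemma 4.2 can locally be chosen to vary smoothly in $t$. So a single $\rho$ is steep enough and satisfies (2) for all nearby $t$. The resulting flows are orbit equivalent by (Q2), hence all transitive. The displayed argument shows that they represent the classes $[\mathcal A_t]$. ∎

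### 4.2. Skeleta

Two nets usually intersect, so Lemma 4.3 does not compare them directly. We therefore use nets that are wide only in small disjoint regions.

An *eye* is the image of
$$\{(x,\,s\,g(x),\,s\,g'(x)):|x|\le r,\ |s|\le1\}$$
under a contact embedding of a neighbourhood of this set. Here $g\ge0$ is smooth and is positive exactly on $(-r,r)$. We require the *leaves* $s=\text{const}$ to be tracks. The *core* is the leaf $s=0$. The *interior*, given by $|x|<r$ and $|s|<1$, is a surface transverse to $X$.

A *skeleton* is a finite family of eyes $E_i$ and closed tracks $L_i$ with the following properties, for some gauge.

- **(S1)** The eyes are disjoint, and every test segment meets the interiors of three different eyes.
- **(S2)** The $L_i$ are disjoint and embedded. Each $L_i$ contains the core of $E_i$, prolonged slightly along the $x$-axis. Apart from this, the tracks meet the eyes transversally in finitely many interior points. The leaves through these points are called *pierced*.
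- **(S3)** The interiors of the eyes, with the pierced leaves removed, block.
- **(S4)** For all $i,j$ there is an orbit segment from $L_i$ to $L_j$ that misses the eyes and meets the tracks only at its ends. Projected along it, $L_i$ and $L_j$ cross transversally.

We will use the following general position fact. Take three disjoint transverse surfaces, each foliated by the level sets of a function. The triples of values attained on a common orbit form a null set in $\mathbb R^3$, since this set is a countable union of smooth images of surfaces. So if finitely many generic leaves are deleted from each surface, no orbit meets deleted leaves in all three.

Piercing points can be moved independently by perturbing the tracks. Hence, given (S1), condition (S3) holds for generic tracks.

**Lemma 4.4.** *Let the flow be controllable, fix a gauge, and let $F\subset M^\circ$ be a compact set containing no orbit segment. Then there is a skeleton whose eyes miss $F$.*

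*Proof.* *Windows.* Choose finitely many small compact transverse discs that together meet the middle third of every test segment. Each point of such a disc can be moved off $F$ by the flow, for an open set of arbitrarily small times. By compactness we obtain finitely many windows that miss $F$, lie in distinct small time-translates of a slightly enlarged disc, and whose interiors cover the disc in projection.

Add these windows to $F$ and continue, treating each disc five times. We obtain disjoint windows such that every test segment meets the interiors of five of them. Give them disjoint boxes that miss the original $F$.

*Eyes.* Cut each window into narrow strips along finitely many generic leaves. By general position, every test segment still meets the interiors of three strips. By compactness, this remains true after we shrink the strips slightly to make them disjoint.

A strip $\{|x|\le r_0,\ |y-y_0|\le\delta,\ p=0\}$ lies in the eye formed by the tracks $y=y_0+s\,\delta g_0(x)$. Here $g_0\le1$ is a bump function, fixed for each window, that equals $1$ on $[-r_0,r_0]$. For narrow strips these eyes lie in the boxes. They are disjoint, so (S1) holds.

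*Tracks.* In one further box, take for each $i$ the two short tracks $y=c_i\pm\tau x$, with distinct small constants $c_i$. In projection, every track of one slope crosses every track of the other slope. By controllability there is a closed track $L_i$ that contains these two tracks and the prolonged core of $E_i$. A generic perturbation of the connecting arcs gives (S2)–(S4). ∎

We now turn a skeleton into a net. Choose $\alpha$ equal to $\pm(dy-p\,dx)$ near each eye. For each $i$, choose a finite union $I_i\subset(-1,1)$ of closed intervals that avoids the pierced values. By (S3), we can take these sets so large that the corresponding open parts of the eyes block.

For $s\in I_i$, replace the core in $L_i$ by the leaf $s$, and push the resulting closed track along the Reeb field for time $\eta s$. Along a track $\xi$ is coorientable, and we choose the sign so that the Reeb field is $\partial_y$ along the leaf. There the pushed track is $y=s\,(g(x)+\eta)$.

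For small $\eta>0$, these tracks sweep out a net $\mathcal A(I,\eta)$. Indeed, the formula shows that the swept surface is embedded near each eye. Elsewhere it is a thin Reeb band around the link $\bigcup L_i$. As $\eta\to0$, any remaining intersections would converge to a piercing point, and $I$ avoids the pierced values. Blocking persists because it is an open condition.

**Lemma 4.5.** *For small $\eta$, the net $\mathcal A(I,\eta)$ is transitive.*

*Proof.* Let $A,A'$ be annuli of the net. By (S4), some rectangle in $A$ flows onto a rectangle in $A'$ without meeting the net in between. Two opposite sides of it lie on the two boundary circles of $A$. The other two sides flow into the two boundary circles of $A'$.

Let $\rho$ be strong, and let $U,V$ be nonempty open sets in the manifold of $X_\rho$. Choose a point of $U$ whose forward orbit does not converge to $\Sigma$. This orbit meets the net infinitely often, since otherwise its tail would be an $X$-orbit containing a test segment.

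The form of Lemma 4.2 is positive on $E^u$. So on the incoming side of an annulus, the unstable curves are graphs $\theta=\theta(s)$ over the whole $s$-range, with $\theta'>-b_-$. These curves have bounded length, and they contract in backward time. Hence the forward orbit of $U$ contains one entire such graph, in some annulus $A$.

On the outgoing side this graph becomes $\theta(s)+\rho(s)$. It winds at least $\deg\rho-c$ times around $A$, where $c$ does not depend on $\rho$. Symmetrically, the backward orbit of $V$ contains a curve that winds at least $\deg\rho-c$ times around the incoming side of some annulus $A'$.

Strong profiles have large degree. So the first curve joins one pair of opposite sides of the rectangle for $(A,A')$, and the second curve joins the other pair. The two curves therefore meet a common orbit, and the forward orbit of $U$ meets $V$. ∎

By Lemma 4.3(b), the class $[\mathcal A(I,\eta)]$ does not depend on small $\eta$, and it is unchanged by small perturbations of the tracks. By Lemma 4.3(a), applied inside $\mathcal A(I\cup I',\eta)$, it does not depend on $I$. We call it the class of the skeleton.

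### 4.3. Proof of Theorem 4.1

*Definition of $\Phi$.* Let $\mathcal O$ be controllable, with a compatible form $Q$. We show that any two skeleta have the same class.

By Lemma 4.4 there is a third skeleton whose eyes miss the eyes of both. So we may assume that the two given families of eyes are disjoint. Perturb the tracks so that the union of the two skeleta satisfies (S2). By (S1) and general position, we can also arrange that each family of eyes still blocks after we remove the leaves pierced by either family of tracks. Choose the sets $I$ to avoid all these leaves. For small $\eta$ the two nets are disjoint, so their classes agree by Lemma 4.3(a).

Next let $(X_t,Q_t)$ be a smooth path of controllable flows with compatible forms, with $\xi$ fixed. At a given $t_0$, choose a gauge whose set $K$ contains the complement of small tubes, and choose a skeleton. All the defining conditions are open, so both remain valid for $t$ near $t_0$. By Lemma 4.3(b), the class is locally constant in $t$. In particular it does not depend on $Q$.

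For an arbitrary $\mathcal O$, define $\Phi(\mathcal O)$ to be this class for any controllable deformation of $\mathcal O$. Lemma 3.1(b) shows that $\Phi$ is well defined and satisfies property 1.

*Property 2.* The flow is controllable by Lemma 3.1(a). Take $Q$ to be its Lyapunov form. The zero profiles satisfy (2) for $Q$. So Lemma 2.2 gives $X_\rho\sim X$ for strong $\rho$.

*Property 3.* Since twisting can be undone, we may assume $n>0$. A $C^0$-small deformation keeps $c$ a track, so we may also assume that $\mathcal O$ is controllable.

Fix a transverse annulus around $c$ foliated by closed tracks. Add $f\alpha^2$ to $Q$, where $f=0$ and $Xf$ is large on this annulus. Then $\dot Q>0$ near $c$. Choose a gauge in which $K$ is the complement of small tubes and of a thin annular flow box around $c$. Take $\varepsilon$ so small that the test segments stay away from $c$.

By Lemma 4.4 and general position, there is a skeleton whose eyes, tracks and (S4)-segments all miss $c$. Perform the twist on a much thinner annulus $B$ around $c$, using a sufficiently steep profile of degree $n$.

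Lemma 2.1(a) is local, and its proof preserves the condition of vanishing on $\xi$. Rescaling $X$ does not affect the sign of $\dot Q$. So $\mathcal O(c,n)$ has a compatible form that equals $Q$ outside a small neighbourhood of $B$ and has positive derivative inside it.

The same gauge and the same skeleton therefore serve for $\mathcal O(c,n)$. They give the same net $\mathcal A$, disjoint from $B$. Every orbit of $\mathcal O(c,n)$ outside $\Sigma$ meets $K$, and hence meets a closed track of $\mathcal A$. Thus $\mathcal O(c,n)$ is controllable.

Consequently, $\Phi(\mathcal O)$ is represented by strong twisting along $\mathcal A$, and $\Phi(\mathcal O(c,n))$ by the same twisting together with the twist along $B$. The form of Lemma 4.2 equals $Q$ near $B$. Lemma 2.2, applied to $\mathcal A\cup\{B\}$, shows that these two flows are almost equivalent. ∎

## 5. Computing the invariant

For a Legendrian flow put $w=w_1(\xi/X)\in H^1(M^\circ;\mathbb Z/2)$.

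**Theorem 5.1.** *The class $\Phi(\mathcal O)$ depends only on the list of tubes $T(d,a)$ and on whether $w=0$.*

*Proof.* **Step 1: the h-principle.** Define a *formal flow* like a Legendrian flow, but allow $\xi$ to be any plane field containing $X$ that is standard near $\Sigma$.

We use Eliashberg's theorem [E] in the form of [BEM, Theorem 1.2], which includes non-coorientable structures. Work relative to a closed set with connected complement, near which the plane fields are a fixed contact structure. Then every plane field is homotopic to a contact structure that is overtwisted in the complement. Moreover, the contact structures with a fixed overtwisted disc include into the plane fields with that disc by a weak homotopy equivalence.

The field $X$ can be carried along any homotopy of plane fields. So every formal flow is homotopic to an overtwisted Legendrian flow.

We claim that two formally homotopic overtwisted Legendrian flows are joined by a deformation. After an isotopy they share a standard overtwisted disc. Near this disc, the homotopy is a loop of plane fields on a ball, with a class in $\pi_1(\mathbb{RP}^2)=\mathbb Z/2$. An isotopy that turns the disc over preserves its contact germ and changes this class. So we may assume that the homotopy is constant near the disc. It is then homotopic, with fixed ends, to a path of contact structures. Carrying $X$ along proves the claim.

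We may therefore define $\Phi$ on homotopy classes of formal flows, using overtwisted representatives.

**Step 2: a local move.** In a small box, take the standard Legendrian unknot, with $tb=-1$ and rotation number $0$. Because its rotation number vanishes, we can deform $X$ within $\xi$, inside the box, so that the unknot becomes a track. Twist along it with $n=-2$.

This is contact $(+1)$-surgery on two parallel copies of the unknot. Topologically it is surgery on the Hopf link with framings $0,0$, so the effect is a connected sum with a contact 3-sphere. The formula of [DGS] gives
$$d_3=\tfrac14(c^2-3\sigma-2\chi)+2=\tfrac14(0-0-6)+2=\tfrac12 .$$
The unique tight structure on $S^3$ has $d_3=-\frac12$. So the new structure is overtwisted. Also, the formal flow has changed inside a ball by a generator of $\pi_3(SO(3))\cong\pi_3(S^2)$.

By Theorem 4.1, this move preserves $\Phi$. Hence it suffices to treat overtwisted flows, and $\Phi$ is invariant under the action of $\pi_3(SO(3))$ on formal flows.

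**Step 3: tangential structures.** A formal flow gives an isomorphism $TM^\circ\cong\mathbb R\oplus L\oplus L$, where $L=\xi/X$. Up to contractible choices, a formal flow is a reduction of the structure group to the subgroup $H\cong\mathbb Z/2$ of $SO(3)$ generated by a half-turn.

Let $G=\mathrm{Spin}(3)\times_{\pm1}\mathbb Z/4$. The group $H$ lifts to the subgroup of $G$ generated by $[i,i]$, and $G/H\cong S^3$. So a formal flow induces a $G$-structure, that is, a line bundle $L$ together with a spin structure on $TM^\circ\oplus L\oplus L$. When $w=0$, we instead orient $L$ and take $G=\mathrm{Spin}(3)$ and $H=1$.

Let $N$ be the complement of small open tubes. Reductions of a given $G$-structure to $H$ are sections of an oriented $S^3$-bundle. Two sections that agree on $\partial N$ differ by an element of $H^3(N,\partial N;\pi_3S^3)=\mathbb Z$. By Step 2, $\Phi$ therefore depends only on the $G$-structure relative to $\partial N$.

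**Step 4: bordism.** The three-dimensional bordism group of $G$-structures is zero. For spin structures this is classical.

In the other case, use the Atiyah–Hirzebruch spectral sequence with $E^2_{p,q}=H_p(\mathbb{RP}^\infty;\Omega_q^{\rm Spin})$. By [Te], the differentials $d_2$ from the rows $q=0,1$ are dual to $Sq^2+w^2$, after reduction mod $2$ when $q=0$. This operator sends $1$ to $w^2$ and $w$ to $w^3$. Hence the maps
$$E^2_{3,0}\to E^2_{1,1},\qquad E^2_{2,1}\to E^2_{0,2},\qquad E^2_{3,1}\to E^2_{1,2}$$
are isomorphisms. Since $E^2_{0,3}=0$, nothing survives in total degree three.

Now take two formal flows with the same tubes, such that $w$ is zero for both or nonzero for both. Let $N_0,N_1$ be the complements of their tubes. When $w=0$, we can match the orientations of $L$ on the boundary tori, because rotating a tube by one prong reverses $L$.

The closed manifold $N_0\cup_\partial(-N_1)$ bounds. So there is a connected $G$-cobordism $W$ from $N_0$ to $N_1$ that is a product along the boundary. Give $W$ a handle decomposition without 0-handles or 4-handles.

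Close up the core of each 1-handle by an arc in $N_0$, chosen so that $w$ vanishes on the resulting circle. This is possible because either $w=0$ on $W$ or $w\ne0$ on $N_0$. Surgery on this circle, with the framing for which the structure extends, trades the 1-handle for a 2-handle. Treat the 3-handles in the same way, starting from $N_1$. We may thus assume that $W$ has only 2-handles.

**Step 5: one 2-handle.** Let $c$ be the attaching circle of a 2-handle over which the $G$-structure of a formal flow extends. Then $w(c)=0$.

Consider a neighbourhood of the circle $y=p=0$ in the model $(\ker(dy-p\,dx),\partial_p)$, with $x\in\mathbb R/\mathbb Z$. Embed it as a tubular neighbourhood of $c$, framed so that twisting of degree one performs the surgery given by the handle.

The model and the given formal flow each determine a framing of this solid torus, and hence a spin structure on it. Both spin structures extend from the boundary over the surgered solid torus. For the model this holds because the twisted flow exists, and for the given flow it holds by hypothesis. Only one of the two spin structures on a solid torus has this property. So the two framings are homotopic.

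We may therefore assume that the formal flow equals the model near $c$. By Step 1, we may also assume that it is a Legendrian flow that is overtwisted away from $c$. Twisting along $c$ preserves both $\Phi$ and overtwistedness. The new $G$-structure agrees with the one induced by the handle outside the new solid torus. It then agrees everywhere, because that solid torus is attached by a 2-cell and a 3-cell.

Doing this for each handle of $W$ and applying Step 3 proves the theorem. ∎

## 6. Proofs of the main theorems

The *type* of a flow is its multiset $D$ together with its orientability.

**Lemma 6.1.** *Almost equivalent transitive pseudo-Anosov flows have the same type.*

*Proof.* Enlarge the removed sets of orbits so that they are nonempty and contain all singular orbits. The orbit equivalence matches the ends of the two complements. The points whose forward orbits tend to the end at $\gamma$ form the stable half-leaves of $\gamma$, and these half-leaves are the path components of that set. So $d(\gamma)$ is preserved.

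These half-leaves are dense. Hence the equivalence preserves the stable foliation, and with it coorientability. Removing regular orbits does not affect coorientability. ∎

**Lemma 6.2.** *Every transitive pseudo-Anosov flow $\phi$ is almost equivalent to a flow as in §2 that has a Lyapunov form, with one tube $T(d,a)$ for each $d\in D(\phi)$. For this flow, $w=0$ if and only if $\phi$ is orientable.*

*Proof.* The stable half-leaves of a closed orbit $\gamma$ trace $d(\gamma)$ parallel curves on the boundary of a tubular neighbourhood. Fried surgery along a slope meeting these curves $k\ge2$ times in total gives an almost equivalent pseudo-Anosov flow with a $k$-pronged orbit ([F]; see [T3, §2.1]).

At each singular orbit choose $k=\max(d(\gamma),2)$. Orbits with $d\le2$ become regular. The others become $d$-pronged with no rotation of the prongs.

By [Sh] and [AT, Theorem 5.11], the resulting transitive flow is orbit equivalent to a smooth pseudo-Anosov flow. Near its singular orbits, such a flow is given by tubes, in bi-Lipschitz charts that are smooth off the core and after a change of time.

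Use a metric that is flat near $\Sigma$, and put
$$Q_1(\zeta)=\int_0^T\big(|d\phi^t\zeta|^2-|d\phi^{-t}\zeta|^2\big)\,dt .$$
This form is bounded. For large $T$,
$$\dot Q_1(\zeta)=|d\phi^T\zeta|^2+|d\phi^{-T}\zeta|^2-2|\zeta|^2\ge|\zeta|^2.$$

In each tube, interpolate between $Q_1$ and $Q_0$ using a cutoff $\chi(\delta\log r)$, where $r^2=u^2+v^2$. The derivative of this cutoff along $X$ is $O(\delta)$. For small $\delta$ we obtain a bounded form $Q$ with $\dot Q>0$. Such a form is positive on $E^u$ and negative on $E^s$, so it is a Lyapunov form.

Finally, $\xi/X$ is transverse to $E^s$ and $E^u$, so it is isomorphic to each of them. ∎

**Lemma 6.3.** *If $\phi$ is orientable, then every $d\in D$ is even and $\sum(d-2)\equiv0\pmod 4$.*

*Proof.* Evenness is immediate. By Lemma 6.2, we may assume that the complement $N$ of the tubes is framed by $X$ and $\xi$.

On the boundary of $T(d,a)$, this framing differs from the translation-invariant framing of the torus by $d/2$ turns along the meridian and by none along the $t$-circle. The quadratic form of the induced spin structure therefore takes the value $1$ on the $t$-circle and $1+d/2$ on the meridian. Its Arf invariant is $(d-2)/2 \bmod 2$. These tori together bound $N$, so their Arf invariants sum to zero. ∎

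**Models.** Fix a type allowed by Theorem A. Choose a flat surface $S$ as follows.

- In the orientable case, $S$ is a translation surface with cone angles $d\pi$ for $d\in D$. It exists by [MS] and has genus $1+\frac14\sum(d-2)$.
- In the non-orientable case, $S$ is a sphere with a quadratic differential having these cone angles and $4+\sum(d-2)$ simple poles.

Perturb the periods to be rational, and rescale. Then $S$ covers the pillowcase $\mathbb T^2/\pm1$, with branching only over the corners. There are only finitely many such covers of each degree. So some power of $\Lambda=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ lifts to an affine map $f$ of $S$ that fixes all cone points and all their prongs.

Suspend $f$, and make the one-pronged orbits regular by Fried surgery. The result is a transitive pseudo-Anosov flow $\mu$ of the given type.

**Lemma 6.4.** *The flow $\mu$ is almost equivalent to a flow as in Lemma 6.2 whose exponents $a$ take any prescribed positive values.*

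*Proof.* Apply Lemma 6.2 to $\mu$; no surgery is needed. The surface $S$ gives a Birkhoff section that is transverse to $\Sigma$. Slide it along the flow so that near $\Sigma$ it consists of discs $t=\text{const}$.

In smaller tubes, replace the constant $a$ by a positive function $a(r)$ that has the prescribed value near $r=0$ and satisfies $(ra)'>0$. For the new vector field,
$$\dot Q_0=2a\,(du^2+dv^2)+2r\,a'(r)\,dr^2>0.$$
So the new flow has the same Lyapunov form. It also has the same Birkhoff section.

The two return maps agree outside small discs around the singular points, so they are isotopic relative to the cone points. Both are pseudo-Anosov, being return maps of Birkhoff sections of pseudo-Anosov flows [F, Br]. Isotopic pseudo-Anosov maps are conjugate [FLP, Exposé 12]. Hence the two flows are almost equivalent. ∎

**Proof of Theorem A.** Lemma 6.1 shows that the type is an invariant. Lemma 6.3 and the models determine which types occur.

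Given $\phi$, represent it as in Lemma 6.2. By Lemma 6.4, represent the model $\mu$ of the same type by a flow with the same tubes. By Theorem 5.1, these two Legendrian flows have the same invariant $\Phi$. By property 2 of Theorem 4.1, $\phi\sim\mu$. ∎

**Proof of Theorem B.** Let $\phi_0,\phi_1$ be given, with models $\mu_0,\mu_1$. Off finitely many closed orbits, each $\mu_i$ is a finite cover of the suspension of $\Lambda$ on the pillowcase.

Let $\Delta$ be a finite set of closed orbits of that suspension. Choose it to contain the corner orbits and the images of all orbits removed in the two equivalences $\phi_i\sim\mu_i$. Then each $\phi_i$, with finitely many closed orbits removed, is orbit equivalent to a finite cover of the complement of $\Delta$. A component of the fibre product of these two covers is a common finite cover. ∎

**Proof of Theorem C.** Suppose that $\phi$ is orientable and has a Birkhoff section of genus $g$. Collapse its boundary components to points. The induced foliation is orientable, so every point has at least two prongs. Each closed orbit $\gamma$ gives a point with at least $d(\gamma)$ prongs. The Euler–Poincaré formula then gives $4g-4\ge\sum_{d\in D}(d-2)$.

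It remains to find, in both cases, a Birkhoff section with the genus of the model surface $S$. By Theorem A, there is a finite set $\Gamma$ of closed orbits such that $\phi$ on $M\setminus\Gamma$ is orbit equivalent to the suspension of $f$ on a punctured copy of $S$. Enlarge $\Gamma$ to contain the singular orbits and the boundary of some Birkhoff section of $\phi$, which exists by [F, Br].

The class of the punctured surface is fibred and is positive on all closed orbits in $M\setminus\Gamma$. By Fried's description of fibred faces [FLP, Exposé 14], it lies in the open cone of cross-sections of the flow blown up along $\Gamma$. A cross-section in this class has the same genus as $S$, and it blows down to a Birkhoff section of $\phi$. ∎
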